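\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}\newcommand{\bw}{\mathbf w}
\newcommand{\rA}{\mathrm A}\newcommand{\rD}{\mathrm D}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cE}{\mathcal E}
\newcommand{\fC}{\mathfrak C}\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\,\mathrm d}
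\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Construction of non-local Anderson operators\\ at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct perturbations of the fractional Laplacian $(-\Delta)^{\alpha/2}$ on $\T^d$, $d>2\alpha$, by a Gaussian noise of the scaling-critical regularity $-\alpha$, with spectral density $|p|^{2\alpha-d}(\log|p|)^{a-1}$. The model is asymptotically free: besides an additive counterterm, it needs a diffusivity diverging like $|\log\eps|^{a/2}$. If $a$ is smaller than an explicit exponent $\Theta(d,\alpha)$, the eigenvalues and the rescaled solution of the parabolic Anderson model converge in probability. The limit is a non-Gaussian function of the noise and does not depend on the mollifier. Its generator is bounded below, has compact resolvent, and obeys a Weyl law with a logarithmic correction. For $a>\Theta$ this conclusion is false. The proof uses no diagrammatic expansion. It runs a renormalisation group flow of positive kernels under the law of the noise conditioned on a convex set of stable potentials.
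\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

This article constructs Anderson operators whose potential has exactly the scaling-critical regularity. Let $\rD=(-\Delta)^{\alpha/2}$ on $\T^d=\R^d/\Z^d$. For a Gaussian noise $\xi$ with covariance $\langle\nabla\rangle^{2\alpha-2\beta-d}$ and $\beta>0\vee(\alpha/2-d/4)$, Ferdinand, Mackowiak and Minguella \cite{FMM} define the operator $\rD-\xi+\infty$ and prove that it satisfies the usual Weyl law. Their expansion has about $\alpha/\beta$ terms, and at $\beta=0$ no expansion of finite length suffices. We show that an operator can still exist at this endpoint. Formally it is
\[
\rA=\infty\cdot\rD-\xi+\infty\,.
\]
More precisely, we study
\begin{equation}\label{eq:A}
\rA_\eps=\nu_\eps\rD-\xi_\eps+\fC_\eps
\end{equation}
with deterministic constants $\nu_\eps>0$ and $\fC_\eps$, together with the parabolic Anderson model
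\begin{equation}\label{eq:PAM}
(\partial_t+\nu_\eps\rD)u_\eps=(\xi_\eps-\fC_\eps)u_\eps\,,\qquad u_\eps(0)=\nu_\eps u_0\,.
\end{equation}
Here $\xi_\eps=\rho_\eps*\xi$ and $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. A \emph{mollifier} $\rho$ is a smooth even probability density supported in the unit ball.

\begin{assumption}\label{ass}
We have $\alpha\in(0,2)$, $d>2\alpha$ and $a>0$. The noise $\xi$ is centred Gaussian with
\[
\EE\langle\xi,f\rangle^2=\|f\|_*^2:=\sum_{p\in2\pi\Z^d}\langle p\rangle^{2\alpha-d}\big(1+\log\langle p\rangle\big)^{a-1}|\hat f(p)|^2\,.
\]
\end{assumption}

\begin{remark}
Such a noise lies in $C^{-\alpha-\eta}$ for every $\eta>0$, but not in $C^{-\alpha}$. The case $a=1$ is the noise of \cite{FMM} at $\beta=0$. The condition $d>2\alpha$ is their condition $\beta>\alpha/2-d/4$, which excludes variance blow-up.
\end{remark}

\subsection{Main results}

Two constants govern the problem:
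\begin{equation}\label{eq:Theta}
b=\frac{2|\mathbb S^{d-1}|}{(2\pi)^d}\,,\qquad
\Theta=\frac{2\,\Gamma(d-\alpha)}{d!\,\Gamma(\alpha)}\left(\frac{\Gamma(\frac{d+\alpha}2)}{\Gamma(\frac{d-\alpha}2)}\right)^2.
\end{equation}
Let $\lambda^\eps_0\le\lambda_1^\eps\le\dots$ be the eigenvalues of $\rA_\eps$. Let $\cZ^\eps_t=\nu_\eps e^{-t\rA_\eps}(x,y)\dd x\dd y$ be the fundamental solution of \eqref{eq:PAM}. We view it as an element of the space $\mathcal M$ of finite positive measures on $\T^d\times\T^d$, with the weak topology.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds and that $a<\Theta$. There are real random variables $\lambda_0\le\lambda_1\le\dots\to\infty$ and random measures $(\cZ_t)_{t>0}$, all measurable functions of $\xi$, with the following properties.
\begin{enumerate}
\item For every mollifier there are deterministic $\nu_\eps$ and $\fC_\eps$, with
\begin{equation}\label{eq:nu}
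\nu_\eps^2\sim\frac ba\,|\log\eps|^a\,,
\end{equation}
such that, in probability as $\eps\to0$, we have $\lambda_n^\eps\to\lambda_n$ for all $n$ and $\cZ^\eps\to\cZ$ in $C((0,\infty),\mathcal M)$.
\item Almost surely, there are linearly independent finite signed measures $\phi_n$ on $\T^d$ such that
\[
\cZ_t=\sum_{n\ge0}e^{-t\lambda_n}\,\phi_n\otimes\phi_n\,.
\]
\item Let $h$ be a real trigonometric polynomial. The eigenvalues of $\rA_\eps-h$ converge in probability to $\lambda_n(\xi+h)$. Set $\nu(\lambda)^2=\frac ba(\frac1\alpha\log\lambda)^a$. Then, in probability as $\lambda\to\infty$,
\begin{equation}\label{eq:Weyl}
\Big(\frac{\nu(\lambda)}\lambda\Big)^{d/\alpha}\#\{n:\lambda_n(\xi+\lambda h)<0\}\longrightarrow\frac{|\mathbb S^{d-1}|}{d(2\pi)^d}\int_{\T^d}h_+^{d/\alpha}\,.
\end{equation}
For $h=1$ the quantity being counted is $\#\{n:\lambda_n<\lambda\}$.
\end{enumerate}
\end{theorem}
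\begin{proof}
See Sections~\ref{sec:conv} and~\ref{sec:Weyl}.
\end{proof}

The exponent $\Theta$ cannot be improved.

\begin{theorem}\label{thm:sharp}
Suppose that Assumption~\ref{ass} holds and that $\limsup_{\eps\to0}\nu_\eps^2/|\log\eps|^a<b/\Theta$. There is $c>0$ such that, for every $t>0$, with probability tending to one,
\[
\big\langle1,e^{-t(\rA_\eps-\lambda_0^\eps)}1\big\rangle\le\eps^c\,.
\]
Thus $\cZ^\eps_t\to0$ whenever $\lambda^\eps_0$ is tight. In particular, the conclusion of Theorem~\ref{thm:main} fails for every $a>\Theta$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:sharp}.
\end{proof}

\begin{remark}\leavevmode
\begin{itemize}
\item Declaring the $\phi_n$ orthonormal gives a Hilbert space which is determined by $\cZ$. On it, $\rA\phi_n=\lambda_n\phi_n$ defines the \emph{critical Anderson operator}. It is self-adjoint, bounded below, and has compact resolvent.
\item The measures $\phi_n$ are limits of $\sqrt{\nu_\eps}$ times normalised eigenfunctions. The normalised eigenfunctions themselves tend weakly to zero, which explains the factor $\nu_\eps$ in the initial condition of \eqref{eq:PAM}.
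\item Taking $h$ of mean zero in \eqref{eq:Weyl} shows that the limit depends on every Fourier mode of the noise. Being positive and random, $\cZ$ is not Gaussian.
\item Theorem~\ref{thm:main} has content for all $d>2\alpha$. For instance $\Theta=1/3$ for $\sqrt{-\Delta}$ on $\T^3$. The pure power law $a=1$ is covered when $\Theta>1$. This holds for each $\alpha>1$ in high dimension, since $\Theta\sim2d^{\alpha-1}/(4^\alpha\Gamma(\alpha))$, and for each $d\ge10$ when $\alpha$ is close to $2$.
\item We do not treat $a=\Theta$, $\alpha=2$ or $d\le2\alpha$, so white noise ($d=2\alpha$) is not covered. Theorem~\ref{thm:sharp} says nothing about larger diffusivities or about limits that are unbounded below. The constants $\nu_\eps,\fC_\eps$ are not given by a formula, and the limit depends on a choice of renormalisation condition.
\end{itemize}
\end{remark}

\subsection{Strategy of proof}

At length $e^{-k}$ the operator should look like $\nu_k\rD-\xi$, with an effective diffusivity $\nu_k$. We will prove that $\partial_k\nu_k^2\sim bk^{a-1}$. If $\nu_k$ is to be of order one at macroscopic scales, this forces $\nu_k^2\sim bk^a/a$. The effective coupling $k^{(a-1)/2}/\nu_k\sim\sqrt{a/(bk)}$ then vanishes at small scales.

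This does not make the problem perturbative. The torus has $e^{dk}$ cells of size $e^{-k}$, and in some of them the noise is $\sqrt{2dk}$ times larger than usual. So at every scale there are wells of relative strength $\sqrt{2da/b}$. They bind a state when this number exceeds $1/\varkappa$, where $\varkappa$ is the sharp constant in \eqref{eq:kappa} below. The threshold is $\Theta=b/(2d\varkappa^2)$.

We implement the flow by killing the stable process at its first long jump. All effective kernels are then positive, and by the Feynman--Kac formula they are convex in the potential. Upper bounds on these kernels therefore define a \emph{convex} set of noises, on which their derivatives are bounded too. Convexity is used in two ways. First, the Gaussian measure conditioned on this set satisfies the Poincar\'e inequality, which controls fluctuations. Second, a configuration with a deep well is joined to a typical one by a Cameron--Martin segment inside the set. A Taylor expansion along this segment reduces the well to a deterministic problem, to which the sharp Sobolev inequality applies.

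A degree argument then tunes the two constants. Applying the same estimates to the difference of two regularisations gives convergence.

\subsection{Literature}

Subcritical Anderson operators were built by Allez and Chouk \cite{AC}, Labb\'e \cite{Lab} and Mouzard \cite{Mo}, among others, using the theories of \cite{GIP,Hai}. The paper \cite{FMM} covers non-local operators in the whole subcritical range with Duch's flow approach \cite{Duc}.

At criticality, Gabriel and Rosati \cite{GR} and Deng and Shen \cite{DS} study white noise on $\T^4$ with coupling $\lambda|\log\eps|^{-1/2}$. For small $\lambda$, the Green function converges to the free one with Gaussian fluctuations. In our notation this resembles a diffusivity much larger than \eqref{eq:nu}. Our normalisation is the analogue of the critical value of $\lambda$, which those papers leave open for their model.

Non-Gaussian limits are known for some other critical problems. One is the stochastic heat flow \cite{CSZ}, where the noise is white in time and the limit is a black noise \cite{GT}. The closest result to ours in spirit is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK}, who construct the scaling limit of a diffusion in a weak log-correlated potential. Its generator is in divergence form, so stability is not an issue there. We know of no earlier construction of a random, semibounded limit for a scaling-critical Anderson operator.

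Several ideas are borrowed. Cutting off long jumps to obtain differential equations for a susceptibility parallels Hutchcroft's treatment of long-range percolation \cite{Hut}. The flow for power-law dispersion and the role of rare wells appear in the physics literature \cite{SGR,Gur}. Tuning by a shooting argument goes back to Bleher and Sinai \cite{BS}, and our decay estimates follow Combes and Thomas \cite{CT}.

\subsection{Notations}

Constants in $\lesssim$ and $O(\cdot)$ depend only on $d,\alpha,a$, unless stated otherwise. We write $\N=\{0,1,\dots\}$ and identify operators with their kernels. We fix
\[
\kappa=\tfrac1{20}\min(1,\alpha,2-\alpha,d/2-\alpha)\,.
\]

\emph{Weights.} A scale is a real number $k\ge1$. We set $\mu_k=e^{\alpha k}$ and
\[
w_k(x)=e^{dk}(1+e^k|x|)^{-d-3}\,,\qquad\bw_k(x_1,\dots,x_n)=\prod_{j<n}w_k(x_j-x_{j+1})\,.
\]
Then $w_k*w_i\lesssim w_k$ for $i\ge k$, and $w_k^2*w_k^2\lesssim e^{dk}w_k^2$.

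\emph{Kernels.} Write $\rD=c_\alpha\int_0^\infty(1-e^{s\Delta})s^{-1-\alpha/2}\dd s$. Let $s_k=s_0e^{-2k}$ and
\[
Q_k=c_\alpha\int_{s_k}^\infty e^{s\Delta}s^{-1-\alpha/2}\dd s\,,\quad\Pi_k=e^{s_k\Delta}\,,\quad P_k=e^{s_k\Delta/20}\,,\quad\pi_{k,x}=P_k\delta_x\,,
\]
where $s_0$ is chosen so that $Q_k1=\mu_k$. Thus $\partial_kQ_k=\alpha\mu_k\Pi_k$. A \emph{mixture at scale $k$} is an integral of the operators $e^{s\Delta}$, $0\le s\le s_k$, against a sub-probability measure. Applying a mixture to any variable preserves, up to a constant, a bound by $\bw_k$.

\emph{Sobolev constants.} By Lieb \cite{Lieb}, for $0<s<d/2$ we have on $\R^d$
\begin{equation}\label{eq:Lieb}
\|f\|_{L^{2d/(d-2s)}}^2\le\mathsf K_s\||\nabla|^sf\|_{L^2}^2\,,\qquad\mathsf K_s=\frac{\Gamma(d/2-s)}{\Gamma(d/2+s)}|\mathbb S^d|^{-2s/d}\,,
\end{equation}
with equality for $f=(1+|x|^2)^{s-d/2}$. By H\"older's inequality,
\begin{equation}\label{eq:kappa}
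\int_{\R^d}hu^2\le\varkappa\,\||\nabla|^{d/2-\alpha}h\|_{L^2}\langle u,\rD u\rangle\,,\qquad\varkappa=\mathsf K_{d/2-\alpha}^{1/2}\mathsf K_{\alpha/2}\,.
\end{equation}
Equality holds for $h=(1+|x|^2)^{-\alpha}$ and $u=(1+|x|^2)^{(\alpha-d)/2}$. Since $|\mathbb S^{d-1}||\mathbb S^d|=2(2\pi)^d/\Gamma(d)$, we indeed have $\Theta=b/(2d\varkappa^2)$. Except in Section~\ref{sec:sharp} we assume $a<\Theta$, and we fix $\theta\in(0,1/10)$ and $r$ such that
\begin{equation}\label{eq:r}
\frac{2a(d+2\theta)}{b(1-4\theta)}<r^2<\frac1{\varkappa^2}\,.
\end{equation}

\section{Deterministic analysis of the flow}

\subsection{General framework}

The operator
\[
L_k=\rD+Q_k=\mu_k+c_\alpha\int_0^{s_k}(1-e^{s\Delta})s^{-1-\alpha/2}\dd s
\]
describes a symmetric L\'evy process killed at rate $\mu_k$. Its symbol is $\mu_k\Omega(e^{-k}p)$, where $\Omega\ge1$ is smooth, $\Omega(0)=1$, and $\Omega(p)-|p|^\alpha$ decays rapidly at infinity together with its derivatives.

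For a bounded potential $V$ with $L_k-V>0$, set
\[
R_k=(L_k-V)^{-1}\,,\qquad B_k=\mu_kR_k\,.
\]
We write $B_k[V]$ and so on when the potential must be specified. By the Feynman--Kac formula, the kernels of $R_k$ and $R_k^2$ are non-negative, and they are increasing and convex in $V$. They decrease in $k$, because for $i\ge k$
\begin{equation}\label{eq:res}
R_k=R_i+R_i(Q_i-Q_k)R_k\,.
\end{equation}

\begin{definition}
Let $(Z_k)$ be a non-increasing family of positive numbers. The \emph{effective kernels} are $S_k=P_kB_kP_k$ and
\begin{align*}
M_k(x,z,y)&=Z_k^{-1}\,B_k\pi_{k,x}(z)\,B_k\pi_{k,y}(z)\,,\qquad T_k=P_kM_k\,,\\
N_k(x,z,z',y)&=Z_k^{-2}\,B_k\pi_{k,x}(z)\,B_k(z,z')\,B_k\pi_{k,y}(z')\,.
\end{align*}
Heat operators applied to $M$, $T$ or $N$ act on the middle variables. Other operators are composed in the outer variables. We write $M_k(u)$ and $N_k(u,u')$ for the operators obtained by testing the middle variables.
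\end{definition}

The first two derivatives of $S_k[V+s\mu_ku/Z_k]$ in $s$ are $M_k(u)$ and $2N_k(u,u)$. For $i\ge k$, the operator $q_{i,k}=\mu_i^{-1}P_i^{-2}(Q_i-Q_k)$ is a mixture at scale $k$ of mass $1-\mu_k/\mu_i$. Put
\[
W_{i,k}=\frac{\mu_k}{\mu_i}P_i^{-1}+q_{i,k}P_iB_k\,,\qquad U_{i,k}=W_{i,k}P_k\,,\qquad G_k=q_{k+1,k}P_{k+1}P_k^{-1}\,.
\]
Since $s_{k+1}>(s_k+s_{k+1})/20$, the deterministic kernel $G_k$ satisfies $0\le G_k\lesssim w_k$.

\begin{lemma}
For $i\ge j\ge k$ we have $B_k=B_iP_iW_{i,k}$ on the range of $P_i$, and
\begin{gather}
U_{i,k}=U_{i,j}U_{j,k}\,,\qquad U_{k+1,k}=e^{-\alpha}P_{k+1}^{-1}P_k+G_kS_k\,,\label{eq:U}\\
M_k=\frac{Z_i}{Z_k}U_{i,k}^*M_iU_{i,k}\,,\label{eq:M}\\
N_k(u,u')=\sum_{l\in k+\N}\frac{\mu_kZ_lZ_{l+1}}{\mu_lZ_k^2}\,U_{l+1,k}^*M_{l+1}(u)\,G_l\,M_l(u')U_{l,k}\,.\label{eq:N}
\end{gather}
For two potentials, indicated by superscripts,
\begin{equation}\label{eq:diff}
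\langle f,(B^1_k-B^2_k)f'\rangle=e^{\alpha(i-k)}\langle W^1_{i,k}f,(S_i^1-S_i^2)W^2_{i,k}f'\rangle\,.
\end{equation}
\end{lemma}
\begin{proof}
The first identity is \eqref{eq:res}. It gives \eqref{eq:M} and, as $B_iP_i$ is injective, the composition rule. The formula for $U_{k+1,k}$ is the definition. For \eqref{eq:N}, insert
\[
R_k=\sum_l(R_l-R_{l+1})=\sum_l\mu_l^{-1}B_{l+1}P_{l+1}G_lP_lB_l\,.
\]
Both sides of \eqref{eq:diff} equal $\mu_k^{-1}\langle B_k^1f,(V^1-V^2)B_k^2f'\rangle$.
\end{proof}

\subsection{Estimates on the effective kernels}

\begin{definition}
A smooth potential $V$ is \emph{tame from scale $\ell$}, with constant $K$, if for all $i\ge k\ge\ell$
\[
L_k-V\ge\frac{\mu_k}{KZ_k}\,,\qquad P_iB_k1\le Ke^{\kappa(i-k)}\,.
\]
\end{definition}

\begin{lemma}\label{lem:ker}
Let $V$ be tame from scale $\ell$, let $i\ge k\ge\ell$, and let $j,j'\in k+\N$. With constants depending on $K$,
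\begin{gather}
P_iB_kP_k\lesssim e^{2\kappa(i-k)}w_k\,,\qquad 0\le U_{i,k}\lesssim e^{2\kappa(i-k)}w_k\quad\text{if }i\ge k+1\,,\label{eq:bU}\\
P_jM_k\lesssim e^{4\kappa(j-k)}\bw_k\,,\label{eq:bM}\\
(P_j\otimes P_{j'})N_k\lesssim e^{4\kappa(j+j'-2k)}w_k(x-z)w_k(z'-y)\sum_{l\in k+\N}e^{-(\alpha-4\kappa)(l-k)}w_{l\wedge j\wedge j'}(z-z')\,.\label{eq:bN}
\end{gather}
\end{lemma}
\begin{proof}
Let $\cE$ be the quadratic form of $L_k-V$. The Schur test for $P_iR_kP_i$ gives
\begin{equation}\label{eq:Schur}
\|P_iv\|_2^2\le K\mu_k^{-1}e^{\kappa(i-k)}\cE(v)\,.
\end{equation}
Fix $y$ and a small $c>0$. Put $u=B_k\pi_{k,y}$, $\chi=ce^k|\cdot-y|$ and $v=e^\chi u\ge0$. If $J$ is the jump kernel of $L_k$, then
\[
\cE(v)-\langle e^{2\chi}u,(L_k-V)u\rangle=\iint v(x)v(x')\big(\cosh(\chi(x)-\chi(x'))-1\big)J(x-x')\dd x\dd x'.
\]
For $s\le s_k$ we have $(\cosh(ce^k|x|)-1)e^{s\Delta}(x)\lesssim c^2e^{2k}s\,e^{2s\Delta}(x)$. So the right-hand side is bounded by a constant times
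\[
c^2\int_k^\infty e^{-2(i-k)}\mu_i\|P_iv\|_2^2\dd i\lesssim c^2\cE(v)\,,
\]
because $\alpha+\kappa<2$. For small $c$ it follows that
\[
\cE(v)\le2\mu_k\langle v,e^\chi\pi_{k,y}\rangle\lesssim\mu_kP_k^2v(y)\lesssim\mu_ke^{dk/2}\|P_kv\|_2\,.
\]
By \eqref{eq:Schur}, $\cE(v)\lesssim\mu_ke^{dk}$. Therefore
\[
\|v\|_2^2\lesssim Z_ke^{dk}\,,\qquad P_iu\lesssim e^{-\chi}P_i^2v\lesssim e^{-\chi}e^{dk}e^{d(i-k)}\,.
\]
Tameness also gives $P_iu\lesssim e^{dk}e^{\kappa(i-k)}$. Take a geometric mean of the two bounds on $P_iu$, with weight $\kappa/d$ on the first. This proves the first estimate in \eqref{eq:bU}, and the second follows from the definition of $U$.

The bound on $\|v\|_2$ and the Cauchy--Schwarz inequality give $T_k\lesssim\bw_k$. Then \eqref{eq:bM} follows from \eqref{eq:M} with $i=j$.

In the $l$-th term of \eqref{eq:N}, apply first $P_{j\vee(l+1)}\otimes P_{j'\vee l}$. By \eqref{eq:bU} and \eqref{eq:bM}, this gives the $l$-th term of \eqref{eq:bN} with $w_l(z-z')$ as middle factor. The remaining heat operators are mixtures at scales $j$ and $j'$. They replace this factor by $w_{l\wedge j\wedge j'}(z-z')$.
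\end{proof}

\subsection{Stable potentials}

The next proposition describes the deepest wells that occur. It is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:model}
There is $K_0\ge1$ such that the following holds for large $\ell$. Let $h$ be a real trigonometric polynomial with frequencies $|p|\ge\ell$ and $\||\nabla|^{d/2-\alpha}h\|_2\le r$. Then, for $i\ge k\ge\ell$ and $t\ge0$,
\[
L_k-h\ge\frac{\mu_k}{K_0}\,,\qquad P_iB_k[h-t\mu_k]1\le\frac{K_0e^{\kappa(i-k)/2}}{1+t}\,,\qquad P_iB_k[h]^21\le K_0e^{\kappa(i-k)/2}\,.
\]
In particular $h$ is tame from scale $\ell$, with $Z\equiv1$.
\end{proposition}

Set $K_1=8K_0$. Fix an integer $n_0$ with $4K_0e^{\kappa(n_0+1)/2}\le e^{\kappa n_0}$. Then fix $\delta\in(0,1]$ with $(1-e^{-\alpha\delta})e^{\kappa n_0}\le1/2$. Note that $e^{2\alpha\delta}\le2$.

\begin{definition}
A potential $V$ is \emph{stable from scale $\ell$} if, for all $k\ge\ell$,
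\begin{equation}\label{eq:stable}
L_k-V>0\,,\qquad P_{k+n_0}B_k1\le e^{\kappa n_0}\,,\qquad P_kB_k^21\le K_1Z_k\,.
\end{equation}
\end{definition}

By the Feynman--Kac formula, stable potentials form a convex set, and lowering a potential preserves stability.

\begin{lemma}\label{lem:stable}
If $V$ is smooth and stable from scale $\ell$, then $L_k-V\ge\mu_k/(K_1Z_k)$ for $k\ge\ell$. Moreover $V$ is tame from scale $\ell-\delta$, with $K\lesssim1$.
\end{lemma}
\begin{proof}
We have $-\partial_kR_k=\alpha\mu_kR_k\Pi_kR_k$. The Schur test for $\Pi_k^{1/2}R_k^2\Pi_k^{1/2}$ bounds the norm of this operator by $\alpha K_1Z_k/\mu_k$. Integrating from $k$ to $\infty$ gives the first claim.

Next, $W_{k+n_0,k}1\le e^{\kappa n_0}$, so $B_k1\le e^{\kappa n_0}B_{k+n_0}1$. Iterating gives $P_iB_k1\le e^{\kappa(i-k+n_0)}$ for $i\ge k\ge\ell$.

Finally let $k\in[\ell-\delta,\ell]$. By the choice of $\delta$, the operator $(Q_\ell-Q_k)R_\ell$ has norm at most $1/2$ on $L^\infty$, so its eigenvalues are at most $1/2$. Hence $L_k-V\ge\frac12(L_\ell-V)$, and the Neumann series gives $R_k1\le2R_\ell1$.
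\end{proof}

\section{Probabilistic estimates and choice of the counterterms}

Put $\Lambda=|\log\eps|$. Call the points of $\delta\N$ \emph{grid scales}, and let $\Lambda^+$ be the first one above $\Lambda+\sqrt\Lambda$. Set
\[
\bar\nu_k=(b/a)^{1/2}(k\wedge\Lambda^+)^{a/2}\,.
\]
A \emph{system} is a tuple $(\eps,\rho,\nu,\fC)$ with $\frac12\le\nu/\bar\nu_{\Lambda^+}\le2$. We attach to it
\[
V=(\xi_\eps-\fC)/\nu\,,\qquad Z_k=\nu/\bar\nu_k\,,\qquad\cC_\ell=\{\xi:V\text{ is stable from scale }\ell\}\,.
\]
Thus $\rA_\eps=\nu(\rD-V)$. The event $\cC_\ell$ is convex and translation invariant.

Its indicator is almost surely continuous in $(\nu,\fC,\xi_\eps)$, for the uniform norm on $\xi_\eps$. Indeed, stability is a closed condition by the gap in Lemma~\ref{lem:stable}. The conditions \eqref{eq:stable} are automatic once $\mu_k\ge2\|V\|_\infty$. Hence they hold near $(\nu,V)$ whenever $V+c$ is stable for some constant $c>0$. The remaining stable configurations meet each line $\xi+\R$ at most once, so they have probability zero.

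\subsection{Fluctuations and running couplings}

Let $\ell\le\Lambda^+$ be a grid scale. Let $\cC$ be either $\cC_\ell$ or its intersection with the corresponding event of a second system. Write $\bE=\EE[\,\cdot\,|\,\cC]$. For a random kernel $F$ set
\[
\|F\|_k=\sup\bw_k^{-1}(\bE|F|^2)^{1/2}\,.
\]
By Brascamp and Lieb \cite{BL}, a Gaussian measure conditioned on a convex set satisfies the Gaussian Poincar\'e inequality:
\begin{equation}\label{eq:BL}
\bE|F-\bE F|^2\le\bE\|\nabla F\|_*^2\,.
\end{equation}
Here $\nabla$ is the $L^2$ gradient in $\xi$. We apply this to smooth functionals of $\xi_\eps$ that are bounded on $\cC$ together with their gradients. For these it follows from the finite-dimensional case by Fourier truncation and the continuity noted above.

\begin{lemma}\label{lem:fluct}
For $\ell-\delta\le k\le2\Lambda$ we have $\|S_k-\bE S_k\|_k+\|T_k-\bE T_k\|_k\lesssim k^{-1/2}$.
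\end{lemma}
\begin{proof}
The gradients of $S_k(x,y)$ and $T_k(x,z,y)$ are $(\mu_k\bar\nu_k)^{-1}\rho_\eps*f$, with respectively
\[
f=M_k(x,\cdot,y)\,,\qquad f=(P_k\otimes1)N_k(x,z,\cdot,y)+(1\otimes P_k)N_k(x,\cdot,z,y)\,.
\]
Split the frequencies into the ball $|p|\le e^k$ and the shells $e^{j-1}<|p|\le e^j$. Since $d/2-\alpha\ge20\kappa$,
\begin{equation}\label{eq:star}
\|f\|_*\lesssim\mu_kk^{(a-1)/2}\Big(\|P_kf\|_1+e^{-dk/2}\sum_{j\in k+\N}e^{-10\kappa(j-k)}\|P_jf\|_2\Big).
\end{equation}
By \eqref{eq:bM} and \eqref{eq:bN}, the bracket is $O(\bw_k)$ everywhere on $\cC$. Since $k^{(a-1)/2}/\bar\nu_k\lesssim k^{-1/2}$, the claim follows from \eqref{eq:BL}.
\end{proof}

\begin{definition}
The \emph{running couplings} are
\begin{gather*}
\sigma_k=\bE B_k1=\bE\int S_k(0,y)\dd y\,,\qquad\tau_k=Z_k^{-1}\bE(B_k1)^2=\bE\iint T_k(x,0,y)\dd x\dd y\,,\\
m_k=\frac1{\sigma_k}-1\,,\qquad\nu_k=\frac{\bar\nu_k\sigma_k^2}{\tau_k}\,,\qquad y_k=\frac{\nu_k^2}{\bar\nu_k^2}-1\,.
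\end{gather*}
For a grid scale $k\le\Lambda^+$, put $\theta_k=\theta(1+e^{(k-\Lambda^+)/\sqrt\Lambda})$. Let
\[
X_k=(\sqrt k\,m_k,\;y_k/\theta_k)\,,\qquad\text{computed with }\cC=\cC_k\,.
\]
A system is \emph{admissible at $\ell$} if $\PP(\cC_k^c)\le e^{-\theta k}$ and $X_k\in[-1,1]^2$ for all grid scales $k\in[\ell,\Lambda^+]$.
\end{definition}

For the rest of this subsection, the systems defining $\cC$ are admissible at $\ell$. The symbol $o(1)$ denotes a quantity tending to zero as $\ell\to\infty$, uniformly in these systems and in the scales considered. A superscript $0$ refers to $V=0$ and $Z\equiv1$.

The couplings satisfy exact equations. Let $\varpi=\Pi_k^{1/2}\delta_0$ and
\[
F_1=\langle\varpi,B_k1\rangle\,,\qquad F_2=Z_k^{-1}\langle\varpi,B_k^21\rangle\,.
\]
Let $\mathsf v_k$ be the variance of $F_1$ and $\mathsf c_k$ its covariance with $F_2$, both under $\bE$. From $\partial_kB_k=\alpha B_k-\alpha B_k\Pi_kB_k$ and stationarity,
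\[
\partial_k\sigma_k=\alpha(\sigma_k-\sigma_k^2-\mathsf v_k)\,,\qquad\partial_k\log(Z_k\tau_k)=2\alpha(1-\sigma_k-\mathsf c_k/\tau_k)\,.
\]
Equivalently,
\begin{equation}\label{eq:exact}
\partial_km_k=-\alpha m_k+\alpha\frac{\mathsf v_k}{\sigma_k^2}\,,\qquad\partial_k\log\nu_k=2\alpha\Big(\frac{\mathsf c_k}{\tau_k}-\frac{\mathsf v_k}{\sigma_k}\Big).
\end{equation}
As $F_1$ and $F_2$ are averages of $S_k$ and $T_k$, Lemma~\ref{lem:fluct} gives $\mathsf v_k,\mathsf c_k=O(1/k)$. At a grid scale $k\ge\ell$, replacing $\cC$ by $\cC_k$ changes $\sigma_k$ and $\tau_k$ by $O(e^{-\theta\ell})$. Together with \eqref{eq:exact}, this shows that for large $\ell$
\begin{equation}\label{eq:apriori}
m_k=o(1)\ \text{ on }[\ell-\delta,2\Lambda]\,,\qquad|y_k|\le3\theta\ \text{ on }[\ell-\delta,\Lambda^+]\,.
\end{equation}

\begin{lemma}\label{lem:typ}
For $\ell-\delta\le k\le3\Lambda/2$ and fixed $n\in\N$, the following are $o(1)$:
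\[
\|S_k-S_k^0\|_k\,,\qquad\|U_{k+n,k}-U^0_{k+n,k}\|_k\,,\qquad|\tau_{k+n}-\tau_k|\,,\qquad\|P_{k+n}(M_k-\tau_kM_k^0)\|_k\,.
\]
\end{lemma}
\begin{proof}
Let $n'\ge1$ be an integer and $i=k+n'$. By \eqref{eq:diff},
\[
S_k-S_k^0=e^{\alpha n'}U_{i,k}^*(S_i-S_i^0)U^0_{i,k}\,.
\]
By Lemma~\ref{lem:fluct} we may replace $S_i$ by $\bE S_i$. The kernel $\bE S_i-S_i^0$ is an even convolution kernel with integral $\sigma_i-1=o(1)$. Lemma~\ref{lem:Taylor} and \eqref{eq:bU} give
\[
\|S_k-S_k^0\|_k\lesssim e^{(\alpha+2\kappa-2)n'}+o(1)\,.
\]
As $n'$ is arbitrary, the first claim follows. The second then follows from \eqref{eq:U}.

Since $Z_i/Z_k=1+o(1)$, formula \eqref{eq:M} now gives, up to $o(1)$,
\[
T_k-\tau_iT_k^0=P_kP_i^{-1}\big(U_{i,k}^{0*}(\bE T_i-\tau_iT_i^0)U^0_{i,k}\big).
\]
The inner kernel has integral zero. By Lemma~\ref{lem:Taylor}, $\|T_k-\tau_iT_k^0\|_k\lesssim e^{-n'}+o(1)$. Integrating gives the same bound for $|\tau_k-\tau_i|$. Using the same $i$ for $k$ and $k+n$, and letting $n'\to\infty$, we obtain the third claim and $\|T_k-\tau_kT_k^0\|_k=o(1)$. The last claim follows from \eqref{eq:M}.
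\end{proof}

\begin{proposition}[Asymptotic freedom]\label{prop:flow}
On $[\ell-\delta,\Lambda^+]$ we have $\partial_km_k=-\alpha m_k+O(1/k)$ and $\partial_ky_k=O(1/k)$. If also $k\le\Lambda-\sqrt\Lambda$, then
\[
\partial_ky_k=\frac{-ay_k+o(1)}k\,.
\]
\end{proposition}
\begin{proof}
Only the last claim remains. Consider the deterministic functions
\[
f_1=\frac{\tau_k}{\mu_k\bar\nu_k}\,\rho_\eps*B_k^0\varpi\,,\qquad f_2=\frac{\tau_k^2}{\mu_k\bar\nu_k}\,\rho_\eps*\big(B_k^0\varpi+(B_k^0)^2\varpi\big).
\]
They arise from $\nabla F_1$ and $\nabla F_2$ on replacing $M_k$ by $\tau_kM_k^0$ and $N_k$ by $\tau_k^2N_k^0$. Each term of \eqref{eq:N} and \eqref{eq:star} is a finite product of bounded factors covered by Lemma~\ref{lem:typ}, and both series converge geometrically. Hence $\bE\|\nabla F_j-f_j\|_*^2=o(1/k)$.

By \eqref{eq:BL}, $F_j-\langle\xi,f_j\rangle$ has variance $o(1/k)$. Since $\|f_j\|_*^2\lesssim1/k$ and $\PP(\cC)=1-o(1)$, the covariances of the variables $\langle\xi,f_j\rangle$ may be computed without conditioning, up to $o(1/k)$. For $k\le\Lambda-\sqrt\Lambda$ the mollifier is negligible, and a Riemann sum approximation gives
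\[
\partial_k\log\nu_k=\frac{\tau_k^2k^{a-1}}{\bar\nu_k^2}\int_{\R^d}2\alpha|p|^{2\alpha-d}\frac{e^{-s_0|p|^2}}{\Omega(p)^3}\frac{\mathrm dp}{(2\pi)^d}+o(1/k)\,.
\]
The identity $\partial_kL_k=\alpha\mu_k\Pi_k$ reads $\alpha\Omega-p\cdot\nabla\Omega=\alpha e^{-s_0|p|^2}$. So the integrand is $|p|^{-d}\,p\cdot\nabla(|p|^{2\alpha}\Omega^{-2})$, and the integral equals $|\mathbb S^{d-1}|/(2\pi)^d=b/2$. Thus $2\partial_k\log\nu_k=(a\tau_k^2+o(1))/k$. To conclude, use $2\partial_k\log\bar\nu_k=a/k$ and $(1+y_k)\tau_k^2=\sigma_k^4=1+o(1)$.
\end{proof}

\subsection{Large fields}

Let $\cG_k$ be the part of $\cC_k$ on which
\begin{equation}\label{eq:G}
P_kB_k[V-K_1\mu_k/Z_k]1\le1/2\,.
\end{equation}

\begin{proposition}\label{prop:large}
If $\ell$ is large and the system is admissible at $\ell$, then $\PP(\cG_k^c)\le e^{-\theta k}$ for $k=\ell-\delta$.
\end{proposition}
\begin{proof}
We take $\cC=\cC_\ell$. Let $\mathcal H$ be the Cameron--Martin space, whose norm is dual to $\|\cdot\|_*$.

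\emph{Step 1: the size of a shift.} For a smooth function $u$, let $u_k$ be its part with frequencies $|p|\le e^k$. For $j\in k+1+\N$, let $u_j$ be its part with $e^{j-1}<|p|\le e^j$. Put
\[
\tn u=\sup_{j\in k+\N}e^{5\kappa(j-k)}\|P_j^{-1}u_j\|_{L^2(w_k)}\,.
\]
Let $\|h\|_{\mathcal H}^2\le2(d+2\theta)k$ and $v=\rho_\eps*h/(\mu_k\bar\nu_k)$. Let $\bar v$ be the part of $v$ with $|\log|p|-k|\le\sqrt k$. For $j>k$ use $w_k\le e^{dk}$, and for $j=k$ bound the supremum norm by Cauchy--Schwarz in frequency. This gives
\[
\tn v+\tn{\bar v}\lesssim1\,,\qquad\tn{v-\bar v}=o(1)\,.
\]
Moreover $\bar h=\tau_k\mu_k\bar v$ satisfies
\[
\||\nabla|^{d/2-\alpha}\bar h\|_2^2\le(1+o(1))\,\tau_k^2\,\frac{2a(d+2\theta)}b\le r^2\,,
\]
by \eqref{eq:apriori} and \eqref{eq:r}. So Proposition~\ref{prop:model} applies to $\bar h$.

\emph{Step 2: comparison with a deterministic well.} Suppose that $\xi'$ and $\xi=\xi'+h$ both lie in $\cC$. For $t\in[0,K_1]$ we compare
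\[
V^1=V(\xi)-\frac{t\mu_k}{Z_k}=V(\xi')+\frac{\mu_k}{Z_k}(v-t)\qquad\text{and}\qquad V^2=\tau_k\mu_k(\bar v-t)\,.
\]
By convexity and Lemma~\ref{lem:stable}, the whole segment from $V(\xi')$ to $V^1$ is tame from scale $k$. The segment from $0$ to $V^2$ is tame too, with $Z\equiv1$.

Fix an integer $n\ge n_0+2$, put $i=k+n$, and write $[F]=\iint w_k(x)|F(x,y)|\dd x\dd y$. Decompose $u=\sum_jP_{j\vee i}(P_{j\vee i}^{-1}u_j)$. Mixtures at scale $k$, and convolutions with $w_l$ for $l\ge k$, are uniformly bounded on $L^2(w_k)$. So \eqref{eq:bM} and \eqref{eq:bN} give, along both segments and uniformly in $n$,
\[
[M_i(u)]\lesssim\tn u\,,\qquad[N_i(u,u)]\lesssim\tn u^2\,.
\]
By Taylor's formula, with errors measured by $[\,\cdot\,]$,
\begin{align*}
S_i[V^1]&=S_i+e^{-\alpha n}\tfrac{Z_i}{Z_k}M_i(v-t)+O(e^{-2\alpha n})\,,\\
S_i[V^2]&=S_i^0+e^{-\alpha n}\tau_kM_i^0(\bar v-t)+O(e^{-2\alpha n})\,.
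\end{align*}
In the first line, $S_i$ and $M_i$ are evaluated at $\xi'$.

For a random three-point kernel $F$, the supremum of $[F(f)]$ over $\|f\|_{L^2(w_k)}\le1$ is at most the $L^2(w_k)$ norm of
\[
z\mapsto w_k(z)^{-1}\iint w_k(x)|F(x,z,y)|\dd x\dd y\,.
\]
By Minkowski's inequality, the expectation of this norm is $O(\|F\|_i)$. Apply this to $F=P_{j\vee i}(M_i-\tau_kM_i^0)$ and sum over $j$, using Lemma~\ref{lem:typ} and \eqref{eq:bM}. We obtain
\[
\big[S_i[V^1]-S_i[V^2]\big]\lesssim e^{-2\alpha n}+Y(\xi')\,,
\]
where $Y\ge0$ does not depend on $h$ or $t$, and $\bE Y=o(1)$ for fixed $n$.

Let $j\in[k,k+n_0+1]$. Then $\pi_{j,0}\lesssim\pi_{k,0}$, so $W^1_{i,k}\pi_{j,0}\lesssim e^{2\kappa n}w_k$. Also $W^2_{i,k}1\lesssim e^{\kappa n}$. By \eqref{eq:diff},
\begin{equation}\label{eq:compare}
\big|P_j(B_k[V^1]-B_k[V^2])1(0)\big|\le Ce^{(\alpha+3\kappa)n}\big(e^{-2\alpha n}+Y(\xi')\big).
\end{equation}
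Given $\eta>0$, choose first $n$ and then $\ell$ large. The set $\mathcal T$ of $\xi'\in\cC$ for which the right-hand side is at most $\eta$ then has probability at least $1/2$.

Both terms on the left of \eqref{eq:compare} have bounded second derivatives in $t$, by \eqref{eq:bN}. So for $\xi'\in\mathcal T$ their first derivatives at $t=0$ differ by $O(\sqrt\eta)$. These derivatives are $-Z_k^{-1}P_jB_k[V(\xi)]^21(0)$ and $-\tau_kP_jB_k[\bar h]^21(0)$. Note that $0.8\le\tau_k\le1.3$. For a small fixed $\eta$, Proposition~\ref{prop:model} therefore shows that $V=V(\xi)$ satisfies
\begin{equation}\label{eq:three}
P_{k+n_0+1}B_k1\le\tfrac12e^{\kappa n_0}\,,\qquad Z_k^{-1}P_{k+1}B_k^21\le2K_0\,,\qquad P_kB_k[V-K_1\mu_k/Z_k]1\le\tfrac12
\end{equation}
at the origin, each with a margin of at least $1/4$.

\emph{Step 3: union bound.} Borell's inequality \cite{Bor} states that if $\PP(\mathcal T)\ge1/2$, then $\xi$ is at $\mathcal H$-distance more than $s$ from $\mathcal T$ with probability at most $e^{-s^2/2}$. So the conclusion of Step 2 holds on $\cC$ outside an event of probability $e^{-(d+2\theta)k}$. By stationarity the same is true at any other point.

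On $\cC$ the three functions in \eqref{eq:three} are $O(e^k)$-Lipschitz, by Lemma~\ref{lem:ker} and heat smoothing. Taking a net of mesh $e^{-k}/k$, we see that \eqref{eq:three} holds on all of $\T^d$ outside an event of probability
\[
e^{-\theta\ell}+Ck^de^{-2\theta k}\le e^{-\theta k}\,.
\]
For $j\in[k,\ell]$ we have $B_j\le e^{\alpha\delta}B_k$ as kernels, and $Z_k\le2Z_j$. Thus \eqref{eq:three} implies \eqref{eq:stable} on $[k,\ell]$, as well as \eqref{eq:G}.
\end{proof}

\subsection{Tuning of the constants}

Fix a large grid scale $\ell_0$, depending only on $d,\alpha,a$. Given $(\eps,\rho)$, parametrise systems by $z\in[-2,2]^2$ through
\[
\nu^2=\bar\nu_{\Lambda^+}^2(1+2\theta z_2)\,,\qquad\fC=\nu\mu_{\Lambda^+}z_1/\sqrt{\Lambda^+}\,.
\]

\begin{proposition}\label{prop:tune}
For every $\rho$ and all small $\eps$, there is an open set $O\subset(-2,2)^2$ such that:
\begin{enumerate}
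\item all systems in $\bar O$ are admissible at $\ell_0$;
\item $X_{\ell_0}$ is continuous on $\bar O$, maps $\partial O$ into $\partial[-1,1]^2$, and has degree one at $0$.
\end{enumerate}
Uniformly over these systems, the value of $y_k$ computed with $\cC_k$ tends to $0$ as the grid scale $k\le\Lambda^+$ tends to infinity. In particular \eqref{eq:nu} holds.
\end{proposition}
\begin{proof}
We construct sets $O_k$ with properties 1 and 2 at scale $k$, by downward induction on the grid.

With probability at least $1-e^{-\Lambda^+}$ we have $\|\xi_\eps\|_\infty\le\eps^{-\alpha}\Lambda^{a+1}$. On this event $V/\mu_{\Lambda^+}=-(z_1+o(1))/\sqrt{\Lambda^+}$, so $V$ is stable from scale $\Lambda^+$. Comparison with constant potentials gives $X_{\Lambda^+}=z+o(1)$. We can thus take $O_{\Lambda^+}=X_{\Lambda^+}^{-1}((-1,1)^2)$.

Suppose that $O_k$ has been constructed. On $\bar O_k$, Proposition~\ref{prop:large} gives the probability bound at scale $k-\delta$, and $X_{k-\delta}$ is continuous. By Proposition~\ref{prop:flow},
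\begin{equation}\label{eq:step}
m_{k-\delta}=e^{\alpha\delta}m_k+O(1/k)\,,\qquad y_{k-\delta}=\begin{cases}(1+a\delta/k)y_k+o(1/k)&\text{if }k\le\Lambda-\sqrt\Lambda\,,\\y_k+O(1/\Lambda)&\text{otherwise.}\end{cases}
\end{equation}
The change of conditioning costs $O(e^{-\theta k})$ and is included in the errors. We always have $\theta_{k-\delta}\le\theta_k$, and in the second case $\theta_k-\theta_{k-\delta}\gtrsim\Lambda^{-1/2}$. Hence, if a coordinate of $X_k$ equals $\pm1$, the same coordinate of $X_{k-\delta}$ has that sign and modulus greater than one.

It follows that the linear homotopy from $X_k$ to $X_{k-\delta}$ does not vanish on $\partial O_k$, and that $O_{k-\delta}=O_k\cap X_{k-\delta}^{-1}((-1,1)^2)$ has its closure in $O_k$. Homotopy invariance and excision complete the induction. We set $O=O_{\ell_0}$.

For the last claim, solve \eqref{eq:step} upwards from $\ell_0$. This gives $k^ay_k=O(1)+o(k^a)$ up to $\Lambda-\sqrt\Lambda$, and the remaining steps contribute $O(\Lambda^{-1/2})$ to $y_k$. Finally, $y_{\Lambda^+}=2\theta z_2+o(1)$.
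\end{proof}

\subsection{Comparison of two regularisations}

Take two systems from Proposition~\ref{prop:tune}, with possibly different $\eps$ and $\rho$. In this subsection $\Lambda=\Lambda^1\wedge\Lambda^2$ and $\fd F=F^1-F^2$. We call the systems \emph{matched} if $\fd m_{\ell_0}=\fd y_{\ell_0}=0$ when these are computed with $\cC=\cC^1_{\ell_0}\cap\cC^2_{\ell_0}$.

\begin{proposition}\label{prop:two}
For matched systems and every grid scale $\ell\in[\ell_0,\Lambda]$, we have
\[
\|\fd S_\ell\|_\ell\lesssim e^{-\kappa(\Lambda-\ell)}\,,\qquad\text{with }\cC=\cC_\ell^1\cap\cC_\ell^2\,.
\]
\end{proposition}
\begin{proof}
Put
\[
\Upsilon=e^{-\kappa(\Lambda-\ell)}+\sup_{k\ge\ell}e^{-\kappa(k-\ell)}\big(\|\fd S_k\|_k+\|\fd T_k\|_k\big)\,,\qquad\Upsilon_k=e^{\kappa(k-\ell)}\Upsilon\,,
\]
and $\mathsf e=|\fd\sigma_\ell|+|\fd\tau_\ell|$. By Lemma~\ref{lem:ker}, $\Upsilon$ is finite. We first prove, without using the matching, that
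\begin{equation}\label{eq:Lip}
\Upsilon\lesssim\mathsf e+e^{-\kappa(\Lambda-\ell)}\,.
\end{equation}

\emph{Fluctuations.} By \eqref{eq:U}, for $j\in k+\N$,
\begin{equation}\label{eq:dU}
\fd U_{j,k}=\sum_{l\in k+\N,\;l<j}U^1_{j,l+1}G_l\,\fd S_l\,U^2_{l,k}\,.
\end{equation}
Hence $\|\fd U_{j,k}\|_k\lesssim e^{2\kappa(j-k)}\Upsilon_j$. The ratio $Z_j/Z_k$ is the same for both systems if $j\le\Lambda$. Otherwise the two ratios differ by at most $1\le\Upsilon_j$. For $|p|\le e^j$, the symbols of the two mollifiers differ by $O(1\wedge e^{j-\Lambda})=O(\Upsilon_j)$.

Now take differences in \eqref{eq:M} and \eqref{eq:N}, one factor at a time. We bound that factor in mean square, and the others by Lemma~\ref{lem:ker}. This shows that $\fd M_k$ and $\fd N_k$ satisfy \eqref{eq:bM} and \eqref{eq:bN} in mean square, with an extra factor $\Upsilon_k$ and with $5\kappa$ in place of $4\kappa$. The series in \eqref{eq:bN} and \eqref{eq:star} still converge. So the proof of Lemma~\ref{lem:fluct} gives, for $\ell\le k\le\Lambda$,
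\begin{equation}\label{eq:dfluct}
\|\fd S_k-\bE\fd S_k\|_k+\|\fd T_k-\bE\fd T_k\|_k\lesssim k^{-1/2}\Upsilon_k\,.
\end{equation}

\emph{Couplings.} It follows that $|\fd\mathsf v_k|+|\fd\mathsf c_k|\lesssim\Upsilon_k/k$. By \eqref{eq:exact} and \eqref{eq:apriori},
\[
|\partial_k\fd m_k+\alpha\fd m_k|+|\partial_k\fd\log\nu_k|\lesssim\Upsilon_k/k\,.
\]
Integrating upwards from $\ell$ gives $|\fd\sigma_k|+|\fd\tau_k|\lesssim\mathsf e+\Upsilon_k/\ell$ for $k\le\Lambda$.

\emph{Means.} Let $i=k+n\le\Lambda$. By \eqref{eq:diff}, $\bE\fd S_k=e^{\alpha n}\bE[U_{i,k}^{1*}\,\fd S_i\,U^2_{i,k}]$. By Cauchy--Schwarz and Lemma~\ref{lem:typ}, replacing both factors $U$ by $U^0$ costs $o(1)\Upsilon_k$ for fixed $n$. Lemma~\ref{lem:Taylor} and \eqref{eq:dfluct} then give
\[
\|\fd S_k\|_k\le Ce^{-(2-\alpha-\kappa)n}\Upsilon_k+C_n\big(\mathsf e+o(1)\Upsilon_k\big).
\]
We treat \eqref{eq:M} in the same way, with $i=k+n'$, and bound the terms containing $\fd U$ by \eqref{eq:dU}:
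\[
\|\fd T_k\|_k\le Ce^{-(1-\kappa)n'}\Upsilon_k+C_{n'}\Big(\sum_{0\le j<n'}\|\fd S_{k+j}\|_{k+j}+\mathsf e+o(1)\Upsilon_k\Big).
\]
Choose $n'$, then $n$, and then $\ell_0$ large. For $k\le\Lambda-n-n'$ we obtain
\[
\|\fd S_k\|_k+\|\fd T_k\|_k\le\tfrac12\Upsilon_k+C\mathsf e\,.
\]
For larger $k$ the left-hand side is bounded, hence $O(e^{\kappa(k-\Lambda)})$. This proves \eqref{eq:Lip}.

\emph{Conclusion.} If $\ell=\ell_0$ then $\mathsf e=0$, and we are done. For general $\ell$, let $\mathsf e'$ be the value of $|\fd\sigma_\ell|+|\fd\tau_\ell|$ computed on the smaller event $\cC^1_{\ell_0}\cap\cC^2_{\ell_0}$. By \eqref{eq:Lip} at scale $\ell_0$, $\mathsf e'\lesssim e^{-\kappa(\Lambda-\ell)}$. The smaller event has probability at least $1/2$, so \eqref{eq:dfluct} gives $|\mathsf e-\mathsf e'|\lesssim\ell^{-1/2}\Upsilon$. This error is absorbed in the left-hand side of \eqref{eq:Lip}.
\end{proof}

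\section{Construction and spectrum of the operator}

\subsection{Convergence}\label{sec:conv}

The \emph{spectral data} of a system are
\[
\Xi=\big((\lambda_n^\eps)_n,\cZ^\eps\big)\in(-\infty,\infty]^\N\times C((0,\infty),\mathcal M)\,.
\]
We give this Polish space a complete bounded metric $\operatorname{dist}$. For fixed $\eps$ and $\xi$, the data depend continuously on $(\nu,\fC)$. Put $E_k=K_1\mu_k\bar\nu_k$ and $\tilde q_k=\mu_k^{-1}P_k^{-2}Q_k$, so that $0\le\tilde q_k\le1$ as an operator.

\begin{lemma}\label{lem:compact}
Fix $k$. Consider a sequence of systems with $\Lambda\ge k$, and for each a configuration in $\cG_k$.
\begin{enumerate}
\item The data $\Xi$ are relatively compact. Every limit point satisfies $\lambda_n\to\infty$ and $\cZ_t=\sum_{\lambda_n<\infty}e^{-t\lambda_n}\phi_n\otimes\phi_n$, with linearly independent measures $\phi_n$.
\item Suppose that two such sequences satisfy $\fd(S_k[V-E/\nu])\to0$ in operator norm for every rational $E>E_k$. Then $\operatorname{dist}(\Xi^1,\Xi^2)\to0$.
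\end{enumerate}
\end{lemma}
\begin{proof}
Let $E\ge E_k$ and $S=S_k[V-E/\nu]$. By \eqref{eq:G} and the Schur test, $\|S\|\le1/2$. Hence $\rA_\eps+E>0$ and
\begin{equation}\label{eq:Neu}
\nu P_k(\rA_\eps+E)^{-1}P_k=\mu_k^{-1}S(1-\tilde q_kS)^{-1}\,.
\end{equation}
Let $\phi_n^\eps$ be $\sqrt\nu$ times the orthonormal eigenfunctions. The resolvent has a non-negative kernel, so \eqref{eq:Neu} gives
\begin{equation}\label{eq:mass}
\sum_n\frac{\langle\phi_n^\eps,f\rangle^2}{\lambda^\eps_n+E_k}\le\|f\|_\infty^2\,,\qquad\text{and hence}\qquad\|\phi^\eps_n\|_1^2\le\lambda_n^\eps+E_k\,.
\end{equation}
Let $j\ge k$, and let $u$ lie in the spectral subspace of $\rA_\eps$ below $\mu_j\bar\nu_j/(2K_1)$. Since $\rA_\eps=\nu(L_j-V-Q_j)$, Lemma~\ref{lem:stable} gives
\begin{equation}\label{eq:nondeg}
\nu\langle u,Q_ju\rangle\ge\frac\nu2\langle u,(L_j-V)u\rangle\ge\frac{\mu_j\bar\nu_j}{2K_1}\|u\|_2^2\,.
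\end{equation}
So this subspace has dimension at most $2\operatorname{Tr}Q_jR_j\le2\operatorname{Tr}S_j\lesssim e^{dj}$. Therefore $\lambda_n^\eps\ge cn^{\alpha/d}-C_k$.

Along a subsequence, each $\lambda_n^\eps$ converges in $(-\infty,\infty]$. If the limit is finite, we may assume by \eqref{eq:mass} that $\phi_n^\eps$ converges weakly to a measure $\phi_n$. The bounds above control the tail of $\cZ_t^\eps=\sum e^{-t\lambda_n^\eps}\phi_n^\eps\otimes\phi_n^\eps$, locally uniformly in $t$. Since $Q_j$ has a smooth kernel, \eqref{eq:nondeg} passes to the limit and gives linear independence. This proves item 1.

Let $f$ be a trigonometric polynomial and let $E\ne E'$ exceed $E_k$. By \eqref{eq:mass},
\[
\frac{\nu\big\langle f,\big((\rA_\eps+E)^{-1}-(\rA_\eps+E')^{-1}\big)f\big\rangle}{E'-E}\longrightarrow\sum_{\lambda_n<\infty}\frac{\langle\phi_n,f\rangle^2}{(\lambda_n+E)(\lambda_n+E')}\,.
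\]
In the setting of item 2, pass to a subsequence along which both sequences converge. By \eqref{eq:Neu}, these limits agree for rational $E,E'$. By uniqueness of the Stieltjes transform, the forms $\sum_{\lambda_n=\lambda}\phi_n\otimes\phi_n$ agree for every real $\lambda$. They determine $\cZ$, and their ranks are the multiplicities of the eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, items 1 and 2]
We first claim that matched systems satisfy
\begin{equation}\label{eq:omega}
\EE\operatorname{dist}(\Xi^1,\Xi^2)\le\omega(\eps^1\vee\eps^2)\,,
\end{equation}
where $\omega$ is non-decreasing and $\omega(0+)=0$. Take a sequence of matched pairs with $\eps^1\vee\eps^2\to0$, and fix a grid scale $k\ge\ell_0$. By Proposition~\ref{prop:two}, $\mathbf 1_{\cC_k^1\cap\cC_k^2}\|\fd S_k\|\to0$ in probability. The law of $\xi-E$ is equivalent to that of $\xi$, and $\xi\in\cC_k$ implies $\xi-E\in\cC_k$ for $E>0$. So the same convergence holds for $\fd(S_k[V-E/\nu])$. Along a subsequence it holds almost surely for all rational $E>0$. Lemma~\ref{lem:compact} and Proposition~\ref{prop:large} now give $\limsup\EE\operatorname{dist}(\Xi^1,\Xi^2)\lesssim e^{-\theta k}$. As $k$ is arbitrary, \eqref{eq:omega} follows.

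Fix one mollifier. For each large integer $n$, Proposition~\ref{prop:tune} provides a reference system with $\eps=e^{-n}$ and $X_{\ell_0}=0$. Take any $\rho$ and any small $\eps$, and let $z\in\bar O$. Subtract the couplings of the reference system from those of $(\eps,\rho,z)$, both computed on the intersection of the two events $\cC_{\ell_0}$. The resulting map
\[
z\mapsto(\sqrt{\ell_0}\,\fd m_{\ell_0},\,\fd y_{\ell_0}/\theta_{\ell_0})
\]
is continuous, and differs from $X_{\ell_0}(z)$ by $O(\sqrt{\ell_0}e^{-\theta\ell_0})<1$. It thus has degree one, and vanishes at some $z^{(n)}_{\eps,\rho}$. This system is matched with the reference system.

By Tychonoff's theorem, the families $(z^{(n)}_{\eps,\rho})_{\eps,\rho}$ have a cluster point $(z_{\eps,\rho})_{\eps,\rho}$ as $n\to\infty$. It defines $\nu_\eps$ and $\fC_\eps$, and \eqref{eq:nu} holds by Proposition~\ref{prop:tune}. By \eqref{eq:omega}, the triangle inequality and continuity in $z$,
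\[
\EE\operatorname{dist}(\Xi_{\eps,\rho},\Xi_{\eps',\rho'})\le\omega(\eps)+\omega(\eps')\,.
\]
So the data converge in probability, to a limit that does not depend on $\rho$.

Take a sequence along which the convergence is almost sure. With probability at least $1-e^{-\theta k}$, the event $\cG_k$ occurs infinitely often along it. Hence the limit almost surely has the form given in Lemma~\ref{lem:compact}. It remains to see that all $\lambda_n$ are finite. This follows from \eqref{eq:Weyl} with $h=1$, whose proof does not use it.
\end{proof}

\subsection{The Weyl law}\label{sec:Weyl}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 3]
We have $\rA_\eps(\xi+h)=\rA_\eps(\xi)-\rho_\eps*h$, and $\rho_\eps*h\to h$ uniformly. The first claim therefore follows from the Cameron--Martin theorem.

Fix a small $t_1>0$. Every large $\lambda$ can be written as $t\mu_k\bar\nu_k$, with $k$ a grid scale and $t\in[t_1,2t_1]$. Then $\bar\nu_k\sim\nu(\lambda)$. Take $\Lambda\ge2k$ and work on $\cC=\cC_k$. By the Birman--Schwinger principle, the number of negative eigenvalues of $\rA_\eps-\lambda h$ is the number of eigenvalues above $1$ of
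\[
\tilde q_k^{1/2}S_k[V+t\mu_kh/Z_k]\,\tilde q_k^{1/2}\,.
\]
By the gap in Lemma~\ref{lem:stable} and a Neumann series, we have in operator norm
\[
S_k[V+t\mu_kh/Z_k]=S_k+tM_k(h)+O_h(t^2)\,,\qquad S_k[t\mu_kh]=S^0_k+tM^0_k(h)+O_h(t^2)\,.
\]
By Proposition~\ref{prop:tune}, $\tau_k\to1$. By Lemma~\ref{lem:typ}, the squared Hilbert--Schmidt norm of $S_k-S_k^0+t(M_k-M_k^0)(h)$ then has mean $o(e^{dk})$. So this operator has, in probability, only $o(e^{dk})$ eigenvalues of modulus above $t^2$.

We now apply the Birman--Schwinger principle backwards and use $0\le Q_k\le\mu_k$. Up to $o(e^{dk})$, uniformly in $\eps$, our count lies between the numbers of negative eigenvalues of the operators $\rD-t\mu_k(h\mp C_ht)$. By the semiclassical Weyl law, these are
\[
(t\mu_k)^{d/\alpha}\Big(\frac{|\mathbb S^{d-1}|}{d(2\pi)^d}\int(h\mp C_ht)_+^{d/\alpha}+o(1)\Big).
\]
The same bounds hold for $h\pm t$, so they pass to the limit $\eps\to0$ with a larger $C_h$. Since $t\mu_k=\lambda/\bar\nu_k$, letting $\lambda\to\infty$ and then $t_1\to0$ proves \eqref{eq:Weyl}.
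\end{proof}

\subsection{Collapse beyond the threshold}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We may take $\fC_\eps=0$. By assumption there is $\varkappa'<\varkappa$ with $\nu_\eps\le\varkappa'\sqrt{2d}\,\Lambda^{a/2}$ for small $\eps$. The inequality \eqref{eq:kappa} is sharp and dilation invariant. So we can choose a widely spread $u\in C_c^\infty(\R^d)$ with $\|u\|_2=1$ and
\[
\varsigma:=\||\nabla|^{\alpha-d/2}(\rho*u^2)\|_2>\varkappa'\langle u,\rD u\rangle\,.
\]
Put $u_x=\eps^{-d/2}u((\cdot-x)/\eps)$. On the torus, $\langle u_x,\rD u_x\rangle\sim\eps^{-\alpha}\langle u,\rD u\rangle$. The Gaussian field $\langle\xi_\eps,u_x^2\rangle$ has standard deviation $(1+o(1))\varsigma\eps^{-\alpha}\Lambda^{(a-1)/2}$.

Its rescaled spectral density can be approximated in $\ell^1$ by a fixed smooth compactly supported function. By Poisson summation, its correlations at distances above $n\eps$ are therefore uniformly small for large $n$ and small $\eps$. Slepian's lemma, on a grid of mesh $n\eps$, shows that its maximum is at least $(1-o(1))\sqrt{2d\Lambda}$ standard deviations, in probability. Hence, for some $c_1>0$ and with probability tending to one,
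\[
\lambda_0^\eps\le-2E\,,\qquad E=c_1\eps^{-\alpha}\Lambda^{a/2}\,.
\]
Let $F=(\xi_\eps-E)_+$. The variance of $\xi_\eps(0)$ is $O(E^2/\Lambda)$, so $\EE\|F\|_2\le E\eps^{2c}$ for some $c>0$ and small $\eps$. Since $0\le e^{-s(\rA_\eps+F)}1\le e^{sE}$, Duhamel's formula gives
\[
\big\langle1,e^{-t(\rA_\eps-\lambda_0^\eps)}1\big\rangle\le e^{t(E+\lambda_0^\eps)}+\|F\|_2\int_0^te^{s(E+\lambda_0^\eps)}\dd s\le e^{-tE}+\frac{\|F\|_2}E\,.
\]
Markov's inequality concludes the proof.
\end{proof}

\appendix
\section{Estimates for deterministic kernels}\label{app}

\subsection{Potentials below the Sobolev threshold}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We first transfer \eqref{eq:Lieb} to the torus. Let $q=2d/(d-2s)$, and take a smooth partition of unity $\sum\chi_j^2=1$ with small supports. Then
\[
\|f\|_q^2\le\sum_j\|\chi_jf\|_q^2\le\mathsf K_s\sum_j\|\chi_jf\|_{H^s(\R^d)}^2\le(\mathsf K_s+\eta)\||\nabla|^sf\|_2^2+C_\eta\|f\|_2^2
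\]
for every $\eta>0$, because $\sum\chi_j\langle\nabla\rangle^{2s}\chi_j$ has principal symbol $|p|^{2s}$. For large $\ell$, the last term is negligible when $f=h$. It is also negligible compared with $\langle f,L_kf\rangle$.

Set
\[
L'=L_k-2\eta\mu_k\ge(1-2\eta)L_k\,,\qquad F=h\mathbf 1_{h>\eta\mu_k}\,,\qquad\mathsf T=F^{1/2}L'^{-1}F^{1/2}\,.
\]
Since $r\varkappa<1$ and $L_k\ge\rD$, we can fix $\eta>0$ so small that $\|\mathsf T\|\le1-\eta$ for large $\ell$. We have $h+\eta\mu_k\le F+2\eta\mu_k$, so $L_k-h\ge\eta\mu_k$. By monotonicity and the resolvent identity,
\[
P_iB_k[h+(\eta-t)\mu_k]1(0)\le\frac{1+I}{1-2\eta+t}\,,\qquad I=\big\langle F^{1/2}L'^{-1}\pi_{i,0},(1-\mathsf T)^{-1}F^{1/2}\big\rangle\,.
\]
Also $B_k[h+\eta\mu_k]\ge\eta B_k[h]^2$ as kernels. By translation, it therefore suffices to prove $I\lesssim e^{\kappa(i-k)/2}$.

Let $n=\lceil i-k\rceil\vee1$ and $\gamma=(d-\alpha)/2$. Split $\T^d$ into the region $A_0=\{|x|>e^{-k}\}$, the annuli $A_m=\{e^{-k-m}<|x|\le e^{-k-m+1}\}$ for $0<m<n$, and the remaining ball $A_n$. Put $f_m=\|F\mathbf 1_{A_m}\|_{d/\alpha}^{1/2}$, so that $\sum f_m^{2d/\alpha}\lesssim1$. The set $\{F>0\}$ has measure $O(e^{-dk})$. The operator $L'^{-1}$ is a rescaled smooth multiplier of order $-\alpha$, so its kernel is $O(|x|^{\alpha-d})$. Hence
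\[
\|F^{1/2}\mathbf 1_{A_m}\|_2\lesssim f_me^{-\gamma(k+m)}\,,\qquad\|F^{1/2}\mathbf 1_{A_m}L'^{-1}\pi_{i,0}\|_2\lesssim e^{\gamma(k+m)}\,.
\]
The blocks of $\mathsf T$ satisfy $\|\mathsf T_{mm'}\|\lesssim f_mf_{m'}e^{-\gamma|m-m'|}$. This follows from the Sobolev inequality if $|m-m'|\le1$, and from the kernel bound otherwise.

Let $N$ be a large integer, and call $m$ \emph{bad} if $f_m>1/N$. The number of bad indices is bounded in terms of $N$. Let $\chi(m)$ have increments $\gamma-\kappa/4$, except that it is constant within distance $N$ of each bad index. Pairs at distance at most $N$ that contain a bad index do not contribute to $e^{\chi}\mathsf Te^{-\chi}-\mathsf T$. By the Schur test,
\[
\|e^\chi\mathsf Te^{-\chi}-\mathsf T\|\lesssim N^{-2}+e^{-\kappa N/4}\,.
\]
Fix $N$ so that the left-hand side is at most $\eta/2$. Then $e^\chi(1-\mathsf T)^{-1}e^{-\chi}$ is bounded. By symmetry,
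\[
\|((1-\mathsf T)^{-1})_{mm'}\|\lesssim e^{-(\gamma-\kappa/4)|m-m'|}\,.
\]
Summing over $m$ and $m'$ gives $I\lesssim n^2e^{\kappa n/4}\lesssim e^{\kappa(i-k)/2}$.
\end{proof}

\subsection{Localisation of translation-invariant kernels}

\begin{lemma}\label{lem:Taylor}
Let $i=k+n$ with $n\ge1$, and write $U=U^0_{i,k}$. If $F$ is a deterministic even convolution kernel, then
\[
\|FU\|_k\lesssim\Big|\int F\Big|+e^{-2n}\|F\|_i\,.
\]
If $F$ is a deterministic translation-invariant three-point kernel, then
\[
\|P_kP_i^{-1}(U^*FU)\|_k\lesssim\Big|\iint F(x,0,y)\dd x\dd y\Big|+e^{-n}\|F\|_i\,.
\]
\end{lemma}
\begin{proof}
The symbol of $U$ is $\Omega(e^{-i}p)\Omega(e^{-k}p)^{-1}e^{-(s_k-s_i)|p|^2/20}$. As a function of $e^{-k}p$, it is bounded in the Schwartz class uniformly in $n$. Hence $|\nabla^jU|\lesssim e^{jk}w_k$ for $j\le2$.

For $|u|\le e^{-k}$ use Taylor's formula, and for $|u|>e^{-k}$ use $w_i(u)\lesssim e^{-3n}w_k(u)$. This gives
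\begin{align*}
\int w_i(u)\,|U(x+u)+U(x-u)-2U(x)|\dd u&\lesssim e^{-2n}w_k(x)\,,\\
\int w_i(u)\,|U(x+u)-U(x)|\dd u&\lesssim e^{-n}w_k(x)\,.
\end{align*}
The first bound proves the first claim. The second allows us to move both outer variables of $F$ to its middle variable, at a cost of $O(e^{-n}\|F\|_i)$. As $P_kP_i^{-1}$ is a mixture at scale $k$, the second claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} R.~Allez, K.~Chouk. \emph{The continuous Anderson hamiltonian in dimension two}. arXiv:1511.02718.
\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi. \emph{Anomalous scaling limit of a Brownian particle in a log-correlated potential}. arXiv:2610.12335.
\bibitem{BS} P.~M.~Bleher, Ya.~G.~Sinai. \emph{Investigation of the critical point in models of the type of Dyson's hierarchical models}. Comm. Math. Phys. \textbf{33} (1973), 23--42.
\bibitem{Bor} C.~Borell. \emph{The Brunn--Minkowski inequality in Gauss space}. Invent. Math. \textbf{30} (1975), 207--216.
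\bibitem{BL} H.~J.~Brascamp, E.~H.~Lieb. \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}. J. Funct. Anal. \textbf{22} (1976), 366--389.
\bibitem{CSZ} F.~Caravenna, R.~Sun, N.~Zygouras. \emph{The critical 2d stochastic heat flow}. Invent. Math. \textbf{233} (2023), 325--460.
\bibitem{CT} J.-M.~Combes, L.~Thomas. \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}. Comm. Math. Phys. \textbf{34} (1973), 251--270.
\bibitem{DS} Y.~Deng, H.~Shen. \emph{The four-dimensional Anderson model: a case study for critical SPDEs}. arXiv:2607.10105.
\bibitem{Duc} P.~Duch. \emph{Flow equation approach to singular stochastic PDEs}. Probab. Math. Phys. \textbf{6} (2025), 327--437.
\bibitem{FMM} L.~Ferdinand, S.~Mackowiak, A.~Minguella. \emph{Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime}. arXiv:2610.05391.
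\bibitem{GR} S.~Gabriel, T.~Rosati. \emph{Fluctuations in the weakly coupled 4D Anderson Hamiltonian}. arXiv:2602.22509.
\bibitem{GT} Y.~Gu, L.-C.~Tsai. \emph{Stochastic heat flow is a black noise}. arXiv:2506.16484.
\bibitem{GIP} M.~Gubinelli, P.~Imkeller, N.~Perkowski. \emph{Paracontrolled distributions and singular PDEs}. Forum Math. Pi \textbf{3} (2015), e6.
\bibitem{Gur} V.~Gurarie. \emph{The theory of avoided criticality in quantum motion in a random potential in high dimensions}. arXiv:1705.03923.
\bibitem{Hai} M.~Hairer. \emph{A theory of regularity structures}. Invent. Math. \textbf{198} (2014), 269--504.
\bibitem{Hut} T.~Hutchcroft. \emph{Critical long-range percolation I: High effective dimension}. arXiv:2508.18807.
\bibitem{Lab} C.~Labb\'e. \emph{The continuous Anderson Hamiltonian in $d\le3$}. J. Funct. Anal. \textbf{277} (2019), 3187--3235.
\bibitem{Lieb} E.~H.~Lieb. \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}. Ann. of Math. \textbf{118} (1983), 349--374.
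\bibitem{Mo} A.~Mouzard. \emph{Weyl law for the Anderson Hamiltonian on a two-dimensional manifold}. arXiv:2009.03549.
\bibitem{SGR} S.~V.~Syzranov, V.~Gurarie, L.~Radzihovsky. \emph{Unconventional localisation transition in high dimensions}. arXiv:1411.4635.
\end{thebibliography}
\end{document}
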